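\documentclass[amsmath,amssymb]{revtex4}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newenvironment{pf}{\par\noindent{\it Proof.} }{\hfill$\square$\par\medskip}
\begin{document}
\title{Extreme waves and the Benjamin-Feir Index:
exponential tails and the highest wave in long irregular records}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the wave heights seen by a single probe when a Gaussian sea with
a continuous spectrum evolves according to the focusing Nonlinear
Schr\"odinger equation. For spectra with exponential wings we prove that,
at every distance beyond an explicit one and for every value of the
Benjamin-Feir Index, the survival function lies between two exponentials
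of the height, uniformly in the duration of the record. We also prove
that the highest wave in a typical record of duration $T$ is of order
$\log T$, whereas linear theory gives $\sqrt{\log T}$. The constants are
explicit. For a small index and a distant probe the upper and lower
constants agree, and the coefficient of $\log T$ is proportional to the
index.
\end{abstract}
\maketitle

\section{Introduction}

How often a wave of a given height occurs, and how high the largest wave
of a long record will be, are two basic questions about a random sea. For
linear narrow-banded waves both were answered in \cite{LONG}. Let
$\xi=H/H_s$ be the wave height in units of the significant wave height.
The survival function and the largest height in a record of duration $T$
are then
\begin{equation}
S(\xi)=e^{-2\xi^2},\qquad \xi_{\max}\sim\sqrt{\tfrac12\log T}.
\label{ray}
\end{equation}

The modulational instability of random waves \cite{ALB} changes these
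statistics, by an amount that depends on the Benjamin-Feir Index (BFI),
the ratio of steepness to bandwidth \cite{JAN}. In the flume experiments
of Onorato {\it et al.} \cite{ONO}, the Rayleigh law (\ref{ray})
described the data for a BFI of $0.2$, but fell well below them at
downstream probes for $0.9$ and $1.2$. Those authors noted that their
data were too few to model the tail.

Several descriptions of the tail have been proposed since. In \cite{MJ}
the Rayleigh law is multiplied by a polynomial containing the kurtosis,
which leaves the Gaussian decay unchanged. In \cite{DGV} the tail is
estimated by computing numerically the most likely initial condition that
produces a given height, and these optimal waves were identified in flume
data in \cite{DGOV}. For very large BFI and very long distances, a Bessel
distribution with an exponential tail was found in \cite{ARS}. It was
derived in \cite{CE} from a soliton gas resolution conjecture.

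The rigorous results known to us concern periodic or quasi-periodic waves
in a weakly nonlinear limit. The Gaussian rate was shown to persist for
the Nonlinear Schr\"odinger (NLS) equation in \cite{GGKS}, and for the
water wave equations in \cite{BGMS}. A smaller rate was obtained for a
two-mode beating model in \cite{GRA}. The closest result is that of Xu
and Li \cite{XL}. Using an Akhmediev breather, they showed that the
Gaussian rate fails for suitably chosen quasi-periodic data, along a
sequence of nonlinearities tending to zero and times tending to infinity.
None of these works determines the form of the tail in the situation of
\cite{ONO}, where the BFI and the probe are fixed and the record is long.

In this paper we treat that situation within the NLS equation. For
spectra with exponential wings, and beyond an explicit distance from the
wave maker, we prove that (\ref{ray}) is replaced by
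\begin{equation}
e^{-(\Lambda_++o(1))\xi}\le S(\xi)\le e^{-(\Lambda_--o(1))\xi},
\qquad
\frac{1-o(1)}{\Lambda_+}\le\frac{\xi_{\max}}{\log T}
\le\frac{1+o(1)}{\Lambda_-}.
\label{main}
\end{equation}
The first statement is uniform in $T$, and the second holds with
probability tending to one. No average or maximum over the distance is
taken. The rate $\Lambda_-$ is inversely proportional to the BFI, and
$\Lambda_+/\Lambda_-\to1$ for small BFI and large distance.

The proof draws on several earlier ideas. The amplitudes of nonlinear
modes add when their phases agree \cite{BT}, and large soliton ensembles
can come into phase all at once \cite{BJM}. The scattering data of a sech
pulse are explicit \cite{SY}. A probability can be bounded below by
translating the Gaussian measure to a deterministic wave \cite{DGV,XL}.
For bounded data without decay, Weyl functions in a domain approaching
the real axis are used in \cite{KWXZ}, and the transfer of mass is used
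in \cite{ATH}. Here we need a bound with an exact leading constant, for
data whose supremum grows with $T$.

Section \ref{sec:bfi} introduces the model. Section \ref{sec:det}
contains two deterministic estimates for a wave inside an arbitrarily
long record. The statistical results are stated and proved in Section
\ref{sec:res}, and their scope is discussed in Section \ref{sec:con}.

\section{The Benjamin-Feir Index and the random sea}\label{sec:bfi}

Let $A$ be the complex envelope of deep water waves with carrier
$(k_0,\omega_0)$ and group velocity $c_g$, at distance $X$ and time $t'$.
Let $\Delta$ be the relative half-width of the frequency spectrum. In the
variables $x=\Delta\omega_0(t'-X/c_g)$, $t=\Delta^2k_0X$ and
$u=k_0\bar A/(\sqrt2\Delta)$, the NLS equation reads
\begin{equation}
iu_t+u_{xx}+2|u|^2u=0. \label{nls}
\end{equation}
Thus $t$ is the distance from the wave maker and $x$ runs along the
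record. With the steepness $\epsilon=k_0H_s/2$, the BFI of \cite{ONO} is
$B=\epsilon/(\sqrt2\Delta)$. As usual for a narrow spectrum we take
$H=2|A|$, so that $\xi=|u|/B$.

Let $G$ be the centered, circular, stationary complex Gaussian process
with
\begin{equation}
\Ex\,G(x)\overline{G(y)}=\frac1{2\pi}\int P(k)e^{ik(x-y)}dk,\qquad
P=\pi B^2s,\qquad \int s\,dk=1 .
\end{equation}
Then $|G|/B$ has the Rayleigh law (\ref{ray}). The spectral shape $s$ is
fixed. For the upper bounds we assume
\begin{equation}
s(k)\le s(0),\qquad s(k)\le Ce^{-b|k|}, \label{S1}
\end{equation}
and for the lower bounds we assume in addition
\begin{equation}
s(k)\ge ce^{-b_1|k|},\qquad \log s\ \text{is Lipschitz}, \label{S2}
\end{equation}
with positive constants. A $\sech^2$ spectrum satisfies both conditions.
A JONSWAP spectrum smoothly cut off outside the band of the wave maker
satisfies (\ref{S1}). It also satisfies (\ref{S2}) once an arbitrarily
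weak background proportional to $e^{-b|k|}$ is added.

The wave maker runs for a finite time. Fix a smooth $\chi$ with
$0\le\chi\le1$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.
For $T\ge1$ we solve (\ref{nls}) with
\[
u_0(x)=\chi_T(x)G(x),\qquad \chi_T(x)=\chi(|x|-T).
\]
The solution is global and is a Schwartz function of $x$. At a fixed
$t>0$ we study
\[
S_T(\xi)=\Prob\big(|u(0,t)|>B\xi\big),\qquad
\xi_{\max}(T)=\max_{|x|\le T}|u(x,t)|/B .
\]

\section{Description of a large wave in a long record}\label{sec:det}

In this section $u_0$ is any smooth function of compact support, $t$ is
fixed, and $\tau\in[0,t]$. We use a large parameter $h$ and put
\[
\rho=h^{3/5},\qquad R=h^{9/10},\qquad M=\int_{-R}^R|u_0|^2dx .
\]
Constants $C$, and the required size of $h$, may depend on $t$ and on the
numbers $\nu$ and $C_*$ introduced below. They never depend on $u_0$, and
in particular not on the length of its support.

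Equation (\ref{nls}) is the compatibility condition of the
Zakharov-Shabat system \cite{ZS}
\[
\psi_x=(-i\lambda\sigma_3+Q)\psi,\qquad
\psi_\tau=(-2i\lambda^2\sigma_3+2\lambda Q+V)\psi,
\]
\[
Q=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix},\qquad
V=i\begin{pmatrix}|u|^2&u_x\\ \bar u_x&-|u|^2\end{pmatrix}.
\]
Write $\lambda=\mu+i\eta$ with $\eta>0$, and
$\theta=\lambda x+2\lambda^2\tau$. Given two solutions $\psi_-$ and
$\psi_+$, put $y_-=e^{i\theta}\psi_-$ and $y_+=e^{-i\theta}\psi_+$, and
let $Z$ be the matrix with columns $y_-,y_+$. We write $|\cdot|$ for both
the Euclidean and the operator norm.

Since $Q$ and $V$ are anti-Hermitian, the two coefficient matrices have
Hermitian parts $\eta\sigma_3$ and $4\mu\eta\sigma_3+2i\eta Q$. This has
three consequences.

(i) As $x$ increases, $|y_-|$ does not increase and $|y_+|$ does not
decrease.

(ii) The logarithms of $|y_\pm|$ and $|Z|$ change at a rate of at most
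$2\eta$ in $x$, and at most $8|\mu|\eta+2\eta|u|$ in $\tau$.

(iii) For every $w>0$,
\[
\big[\partial_\tau+(\pm w-4\mu)\partial_x\big]\log|y_\mp|
\le 2\eta|u|^2/w .
\]
Indeed, for $y_-=(y_1,y_2)$ the left side is at most
$\eta(4|u||y_1||y_2|-2w|y_2|^2)/|y_-|^2$, and one completes the square.
The case of $y_+$ is symmetric.

\subsection{Local substitutes for the Jost solutions}

At $\tau=0$ the ratio $m=y_2/y_1$ satisfies the Riccati equation
\begin{equation}
m'=2i\lambda m-\bar u_0-u_0m^2 . \label{ric}
\end{equation}
We truncate its formal solution to
$p=\sum_{j=1}^{100}r_j(2i\lambda)^{-j}$, where $r_1=\bar u_0$ and
$r_{j+1}=r_j'+u_0\sum_{k+l=j}r_kr_l$.

\begin{lemma}\label{lem:ric}
Let $|\lambda|$ be large and $\eta\ge|\lambda|^{-4}$. Suppose that
$|\partial^ju_0|\le K=|\lambda|^{9/10}$ on $[x_0,x_1]$ for
$0\le j\le100$. Then the solution of (\ref{ric}) with $m(x_0)=p(x_0)$
exists on this interval, and
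\[
|m-p|\le2|\lambda|^{-5},\qquad |m|\le\tfrac12,\qquad
|\partial m(x)/\partial x_0|\le e^{-\eta(x-x_0)} .
\]
\end{lemma}

\begin{pf}
Each $r_j$ is a differential polynomial of degree at most $j$, so
$|r_j|+|r_j'|\le CK^j$. Hence $|p|\le1/4$, and the residual
$E=p'-2i\lambda p+\bar u_0+u_0p^2$ satisfies
$|E|\le CK^{101}|\lambda|^{-100}\le|\lambda|^{-9}$. Direct computation
gives
\begin{equation}
-2\re(u_0p)=\big[\log(1+|p|^2)\big]'
+\frac{4\eta|p|^2-2\re(\bar pE)}{1+|p|^2}. \label{id}
\end{equation}
Also $(m-p)'=[2i\lambda-2u_0p-u_0(m-p)](m-p)-E$. For
$d=|m-p|/(1+|p|^2)$ it follows that
\[
d'\le\big(-2\eta+4\eta|p|^2+2|p||E|+2Kd\big)d+|E|\le-\eta d+|E|
\]
as long as $d\le2|\lambda|^{-5}$. Therefore $d\le|\lambda|^{-5}$
throughout, which proves the first two bounds.

Finally, $\partial m/\partial x_0=E(x_0)\exp\int_{x_0}^x(2i\lambda-2u_0m)$.
Identity (\ref{id}), applied to $m$ with zero residual, bounds the
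modulus of the exponential by $\frac54e^{-\eta(x-x_0)}$.
\end{pf}

Assume for the moment that, for some $t_1\le t$,
\begin{align}
|\partial^ju_0(x)|&\le h^{1/2}+\log(1+|x|)
&&(x\in\mathbb R,\ 0\le j\le100),\label{A1}\\
\int_{-R}^R|u(x,\tau)|^2dx&\le h &&(0\le\tau\le t_1).\label{A2}
\end{align}
We work in the domain
\[
\Omega=\{\lambda:\ |\lambda|>\kappa,\ \eta>|\lambda|^{-4}\},
\]
with $\kappa=\rho$. We also allow $\kappa=h^{1/4}$, provided that
\begin{equation}
|\partial^ju_0(x)|\le h^{1/5}+\log(1+|x|)
\qquad(|x|\ge R,\ 0\le j\le100). \label{A3}
\end{equation}

Put $D=\max(\rho,|\lambda|)^8$. For $\lambda\in\bar\Omega$, Lemma
\ref{lem:ric} applies on $[-D,-R]$, and on all of $[-D,R]$ if
$|\lambda|\ge\rho$. Call its solution $m_-$. The reciprocal ratio
$y_1/y_2$, reflected in $x$, obeys (\ref{ric}) with potential
$\bar u_0(-x)$. Starting from $x=D$, we obtain in the same way a ratio
$m_+$. From now on $y_\pm$ are the solutions fixed by
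\[
y_-(-R,0)=\big(1,\,m_-(-R)\big),\qquad y_+(R,0)=\big(m_+(R),\,1\big).
\]
These conditions ignore the distant part of the record. The price is that
$Z$ is only approximately analytic in $\lambda$.

Let $\omega=\min(1,\rho^2/|\lambda|^2)$. We call a bounded, locally
Lipschitz, vector or matrix function $f$ on $\bar\Omega$ {\it tame} if
$\bar\partial f$ has compact support in $\{|\lambda|\ge\rho\}$ and
\[
|\bar\partial f|\le Ce^{-|\lambda|^4/4}\ \text{ in }\Omega,\qquad
\log|f|\le C\omega\ \text{ on }\partial\Omega .
\]

\begin{lemma}\label{lem:Z}
For $|x|\le R/8$ and $\tau\le t_1$, the matrix $Z(x,\tau)$ is tame. As
$\lambda=i\eta\to i\infty$ with $u_0$ fixed,
\begin{equation}
Z=I-\frac1{2\eta}\begin{pmatrix}M_-&u\\ \bar u&M_+\end{pmatrix}
+O(\eta^{-2}), \label{exp}
\end{equation}
where
\[
M_-=\int_{-\infty}^x|u(\cdot,\tau)|^2-\int_{-\infty}^{-R}|u_0|^2,\qquad
M_+=\int_x^\infty|u(\cdot,\tau)|^2-\int_R^\infty|u_0|^2 .
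\]
By conservation of mass, $M_-+M_+=M$.
\end{lemma}

\begin{pf}
{\it Very large $\lambda$.} Once $(-D,D)$ contains the support of $u_0$,
we have $y_-=J_-/J_{-,1}(-R,0)$ and $y_+=J_+/J_{+,2}(R,0)$. Here $J_-$
and $J_+$ are the Jost functions, which tend to $(1,0)$ at $-\infty$ and
to $(0,1)$ at $+\infty$ respectively. They are analytic and have norm at
most one, and the two denominators tend to one as $\lambda\to\infty$
\cite{ZS}. Thus $Z$ is bounded, and $\bar\partial Z$ has compact support.
Formula (\ref{exp}) follows from the classical expansion
\[
J_-=\Big(1-\frac1{2\eta}\int_{-\infty}^x|u|^2,\ -\frac{\bar u}{2\eta}\Big)
+O(\eta^{-2})
\]
and its mirror image.

{\it The $\bar\partial$ derivative.} By (\ref{A2}) there is
$x'\in[x,x+1]$ with $\int_0^\tau|u(x',\cdot)|\le t\sqrt h$. Follow the
path $(-R,0)\to(x',0)\to(x',\tau)\to(x,\tau)$. The propagator of $y_-$ is
entire in $\lambda$, and by (ii) its norm is at most
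$e^{C\eta(R+|\lambda|)}$ for $|\lambda|\ge\rho$. The only dependence on
$\bar\lambda$ is through $D$, which is constant for $|\lambda|<\rho$. The
same is true of $y_+$. Since $\eta D\ge|\lambda|^4$, Lemma \ref{lem:ric}
gives
\[
|\bar\partial Z|\le C|\lambda|^7e^{-\eta D/2}\le Ce^{-|\lambda|^4/4}.
\]

{\it The region $|\lambda|\le\rho$.} For $a\in[0,R/8]$, (i) gives
$|y_-(x,\tau)|\le|y_-(x-a,\tau)|$. Follow the line of (iii), with
$w=R/(4t)$, back from $(x-a,\tau)$ to $\tau=0$. It stays in $[-R,R]$,
where initially $|y_-|\le\sqrt2$ by (i). Integrating (iii), averaging
over $a$ and using (\ref{A2}), we find
\[
\log|y_-(x,\tau)|\le\log\sqrt2+64\,t^2\rho h/R^2\le C .
\]
The same bound holds for $y_+$.

{\it The boundary with $|\lambda|>\rho$.} Here $\eta=|\lambda|^{-4}$. On
$[-R,R]$, Lemma \ref{lem:ric} and (\ref{A1}) give
\[
m_-=\frac{\bar u_0}{2i\lambda}+O\Big(\frac h{|\lambda|^2}\Big),\qquad
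m_+=\frac{u_0}{2i\lambda}+O\Big(\frac h{|\lambda|^2}\Big).
\]
Since $|1/\lambda-1/\bar\lambda|=2\eta/|\lambda|^2$, we get
$m_++\bar m_-=O(h/|\lambda|^2)$. Together with (i), this shows that at
$\tau=0$
\[
|Z|^2\le\max_\pm|y_\pm|^2+|\langle y_-,y_+\rangle|\le1+Ch/|\lambda|^2 .
\]
By (ii), the passage from $(x',0)$ to $(x,\tau)$ adds at most
$C|\lambda|^{-3}$ to $\log|Z|$. Hence $\log|Z|\le C\omega$.
\end{pf}

The next lemma is a version of the Carleman inequality. It turns boundary
bounds and zeros into information at infinity.

\begin{lemma}\label{lem:car}
Let $f$ be tame, with $\log|f(i\eta)|=-F/(2\eta)+O(\eta^{-2})$.

(a) We have $|f|\le C$ in $\Omega$, and $F\ge-C\rho$.

(b) Fix $\nu\in(0,1)$ and $C_*\ge1$, and let $h=C_*N^2$ and
$\kappa=h^{1/4}$. Suppose that for each integer $j\in[\nu N,N]$ there is
a point $\lambda_j$ with $|\lambda_j-ij|\le e^{-6N}$ and
$|f(\lambda_j)|\le e^{-3N}$. Then $F\ge4\sum_jj-C\kappa\rho$.
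\end{lemma}

\begin{pf}
(a) The function
\[
g(\lambda)=\frac1\pi\int_\Omega\frac{z+i}{\lambda+i}\,
\frac{\bar\partial f(z)}{\lambda-z}\,d^2z
\]
satisfies $\bar\partial g=\bar\partial f$ and
$|g|\le e^{-h}|\lambda|^{-2}$. So $\log|f-g|$ is subharmonic, bounded
above, and at most $C\omega$ on $\partial\Omega$. The harmonic function
$U=\re[\rho/(\rho-i\lambda)]$ satisfies $\omega/4\le U\le1$ in the upper
half-plane. The Phragm\'en-Lindel\"of principle gives $\log|f-g|\le CU$
in $\Omega$. Since $U(i\eta)=\rho/(\rho+\eta)$, both claims follow.

(b) Let $\mathcal B=\prod_j(\lambda-\lambda_j)/(\lambda-\bar\lambda_j)$,
and let $\mathcal B_j$ be this product without its $j$th factor. Then
\begin{equation}
|\mathcal B_j(\lambda_j)|\ge\frac12\prod_{\substack{1\le k\le N\\k\ne j}}
\frac{|j-k|}{j+k}=\frac{j!^2\,(N-j)!}{(N+j)!}\ge9^{-N}, \label{multi}
\end{equation}
by the multinomial theorem. The interpolant
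\[
\Pi(\lambda)=\sum_j(f-g)(\lambda_j)\,
\frac{\mathcal B_j(\lambda)}{\mathcal B_j(\lambda_j)}
\Big(\frac{\lambda_j+i}{\lambda+i}\Big)^2
\]
therefore satisfies $|\Pi|\le|\lambda|^{-2}$. The function
$(f-g-\Pi)/\mathcal B$ is analytic and bounded in $\Omega$. On
$\partial\Omega$ we have $\eta\le\kappa=o(N)$, so
\[
-\log|\mathcal B|\le\sum_j
\frac{2\eta\,{\rm Im}\,\lambda_j}{|\lambda-\lambda_j|^2}
\le C\eta\le C\kappa\omega .
\]
As in (a), $\log|f-g-\Pi|\le\log|\mathcal B|+C\kappa U$ in $\Omega$. It
remains to note that
$\eta\log|\mathcal B(i\eta)|\to-2\sum_j{\rm Im}\,\lambda_j$.
\end{pf}

\subsection{The height is limited by the nearby initial mass}

Put $h(x)=[h^{1/2}+\log(1+|x|)]^2$ and $R(x)=h(x)^{9/10}$. We call a
function $v$ {\it $h$-admissible} if, for all $x$ and all $0\le j\le100$,
\[
|\partial^jv(x)|^2\le h(x),\qquad
\int_{|y-x|\le R(x)}|v|^2dy\le\frac{h(x)}{100}.
\]
Such functions form a convex symmetric set.

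\begin{proposition}\label{prop:up}
If $u_0$ is $h$-admissible and $h$ is large, then (\ref{A1}) and
(\ref{A2}) hold with $t_1=t$, and
\[
|u(x,t)|\le\tfrac12M+C\rho\qquad(|x|\le R/8).
\]
\end{proposition}

\begin{pf}
Suppose first that (\ref{A2}) holds. Lemmas \ref{lem:Z} and
\ref{lem:car}(a) show that the smallest eigenvalue of the Hermitian
matrix in (\ref{exp}) is at least $-C\rho$. Hence $M_\pm\ge-C\rho$ and
$|u|\le M/2+C\rho$. Moreover,
\begin{equation}
\int_{-R/8}^{R/8}|u(\cdot,\tau)|^2=M-M_-(-R/8)-M_+(R/8)\le M+C\rho
\le\frac h{50}. \label{gain}
\end{equation}

To prove (\ref{A2}), let $t_1\le t$ be the largest number such that the
mass in $|y-x|\le R(x)$ is at most $h(x)$ for all $x$ and all
$\tau\le t_1$. We have $h(x+y)^{1/2}\le h(x)^{1/2}+\log(1+|y|)$. Thus the
solution translated by $x$ satisfies (\ref{A1}) and (\ref{A2}), and hence
(\ref{gain}), with parameter $h(x)$.

For $|y-x|\le R(x)$, the ratio $h(y)/h(x)$ tends to one uniformly as
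$h\to\infty$. So this interval is covered by ten intervals, each of mass
at most $h(x)/25$. Its own mass at $\tau=t_1$ is then below $h(x)/2$.
Since $u$ is continuous in $\tau$ with values in $L^2(\mathbb R)$, we
must have $t_1=t$.
\end{pf}

\subsection{Wave groups that reach this limit at a prescribed probe}

\begin{proposition}\label{prop:low}
Let $4t/\pi$ be an odd integer, and fix $0<\nu\le1/10$ and $C_*\ge1$. For
an integer $N$ put $q=(N+\frac12)\sech x$ and $h=C_*N^2$. Suppose that
$u_0$ is $h$-admissible, satisfies (\ref{A3}), and obeys
\[
|u_0-q|\le e^{-9N}\quad(|x|\le10/\nu),\qquad
|u_0|\le q+N^{1/20}\quad(|x|\le R).
\]
Then $|u(0,t)|>(1-3\nu^2)N^2$ for large $N$.
\end{proposition}

\begin{pf}
{\it The pure pulse.} A superscript $0$ refers to the potential $q$ at
$\tau=0$. According to \cite{SY}, $J^0_{-,1}$ is the hypergeometric
function ${}_2F_1(N+\frac12,-N-\frac12;\frac12-i\lambda;z)$, where
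$z=(1+\tanh x)/2$, and
\[
a(\lambda):=\det(J^0_-,J^0_+)
=\frac{\Gamma(\frac12-i\lambda)^2}{\Gamma(N+1-i\lambda)\Gamma(-N-i\lambda)}.
\]
By symmetry, $J^0_+(x)$ is $J^0_-(-x)$ with its components exchanged. At
the zeros $\lambda=ij$, $j=1,\dots,N$, we therefore have
$J^0_-(0)=\beta^0_jJ^0_+(0)$ with $\beta^0_j=\pm1$. At such a zero
$J^0_{-,1}$ is $(1-z)^{j+1/2}$ times a Jacobi polynomial with $N-j$
simple zeros in $(0,1)$, while $J^0_{+,1}<0$ for large $x$. Hence
$\beta^0_j=(-1)^{N+1-j}$.

By (\ref{multi}) and the inequality
$\Gamma(j+\frac12)^2\ge j!^2/(j+\frac12)$,
\begin{equation}
|a'(ij)|=\frac{\Gamma(j+\frac12)^2(N-j)!}{(N+j)!}\ge\frac{9^{-N}}{N+1}.
\label{ap}
\end{equation}
Differentiating the determinant, and using $|J^0_\pm|\le1$ with Cauchy's
estimate, we also get $|J^0_+(0;ij)|\ge9^{-N}/(CN)$.

{\it The perturbed eigenvalues.} Take $\kappa=h^{1/4}$. Lemma \ref{lem:Z}
applies, by Proposition \ref{prop:up}. Define
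\[
\alpha_-=y_{-,1}(-1/\nu,0),\qquad \alpha_+=y_{+,2}(1/\nu,0).
\]
Consider the discs $|\lambda-ij|\le1/2$ with $\nu N\le j\le N$. They lie
in $\Omega\cap\{|\lambda|<\rho\}$, where $Z$ is analytic.

For $1/\nu\le|x|\le R$, both $|u_0|$ and $q$ are at most $\eta/4$, so
(\ref{ric}) preserves the unit disc. Thus $m_-$ continues up to
$x=-1/\nu$ with $|m_-|\le1$, and $\alpha_-\ne0$. Likewise $|m^0_-|\le1$
for $x\le-1/\nu$. Subtracting the two Riccati equations on
$[-10/\nu,-1/\nu]$ gives
\[
|m_--m^0_-|'\le-\nu N|m_--m^0_-|+2e^{-9N}.
\]
So $m_--m^0_-=O(e^{-9N})$ at $x=-1/\nu$. The same reasoning applies on
the right.

Put $\varphi_\pm=y_\pm(0,0)/\alpha_\pm$. The propagators from $\pm1/\nu$
to $0$ are contractions by (i), so Duhamel's formula yields
\begin{equation}
\varphi_\pm=J^0_\pm(0)/\alpha^0+O(e^{-9N}). \label{phi}
\end{equation}
Here $\alpha^0=J^0_{-,1}(-1/\nu)=J^0_{+,2}(1/\nu)$, with $|\alpha^0|\le1$
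and $|J^0_\pm(0)/\alpha^0|\le\sqrt2$. In particular,
$\det(\varphi_-,\varphi_+)=a/(\alpha^0)^2+O(e^{-9N})$.

On the circle $|\lambda-ij|=e^{-6N}$, Taylor's formula with (\ref{ap})
and $|a|\le1$ gives $|a|\ge e^{-6N}9^{-N}/(CN)$. This is much larger than
$e^{-9N}$. By Rouch\'e's theorem the determinant vanishes at some
$\lambda_j$ inside the circle. At that point (\ref{phi}) and Cauchy's
estimate give $|\varphi_+|\ge9^{-N}/(CN)$ and
$|\varphi_--\beta^0_j\varphi_+|\le Ce^{-6N}$. Hence
\[
\varphi_-=\beta_j\varphi_+,\qquad \beta_j=\beta^0_j+o(e^{-3N}).
\]

{\it The phases at the probe.} Two solutions of the linear system that
are proportional at one point are proportional everywhere. At
$(x,\tau)=(0,t)$ and $\lambda=\lambda_j$ this gives
\[
\alpha_+y_-=\beta_je^{4i\lambda_j^2t}\alpha_-y_+ .
\]
Since $e^{-4ij^2t}=(-1)^j$, every factor $\beta_je^{4i\lambda_j^2t}$
equals $\beta=(-1)^{N+1}$ up to $o(e^{-3N})$.

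Now let $f=[\alpha_+y_-(0,t)-\beta\alpha_-y_+(0,t)]/\sqrt2$. The
$\alpha_\pm$ are entries of tame matrices, all factors are bounded by
Lemma \ref{lem:car}(a), and $|f|\le|Z(0,t)|\max|\alpha_\pm|$. So $f$ is
tame, and $|f(\lambda_j)|\le e^{-3N}$. By (\ref{exp}), its coefficient at
infinity is
\[
F=\tfrac12M-\beta\re u(0,t)+\tfrac12M',\qquad
M'=\int_{1/\nu\le|x|\le R}|u_0|^2 .
\]
Because $RN^{1/10}=o(N^2)$, we have $M\le(2+o(1))N^2$ and
$M'\le(4e^{-2/\nu}+o(1))N^2\le\nu^2N^2$. Because $\kappa\rho=o(N^2)$,
Lemma \ref{lem:car}(b) gives $F\ge(2-2\nu^2-o(1))N^2$. Therefore
$|u(0,t)|\ge(1-\frac52\nu^2-o(1))N^2$.
\end{pf}

\section{Statistical results}\label{sec:res}

We first define the two rates in (\ref{main}). The smaller one is
\begin{equation}
\Lambda_-=\frac2{\pi s(0)B}.
\end{equation}
For $t>b_1^2/(4\pi)$, choose any $L>b_1/\pi$ such that $4t/(\pi L^2)$ is
an odd integer, for example $L=\sqrt{4t/\pi}$. Choose also any
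$\nu\in(0,1/10]$, and put
\begin{equation}
\Lambda_+=\frac1{1-3\nu^2}\left[\frac L{2B}\int
\frac{\sech^2(\pi kL/2)}{s(k)}\,dk
+10^4BL\Big(1+\frac L{\nu b}\Big)\right]. \label{Lp}
\end{equation}
This is finite by (\ref{S2}). The numerical constant has not been
optimized.

\begin{theorem}[survival function]\label{th:tail}
Let $B>0$ and $t>0$, and assume (\ref{S1}).

(a) We have
\[
\limsup_{\xi\to\infty}\ \frac1\xi\log\,\sup_{T\ge1}S_T(\xi)\le-\Lambda_- .
\]

(b) If (\ref{S2}) holds and $t>b_1^2/(4\pi)$, then
\[
\liminf_{\xi\to\infty}\ \frac1\xi\log\inf_{T\ge1+10L/\nu}S_T(\xi)
\ge-\Lambda_+ .
\]

(c) Assume (\ref{S2}), and let $B\to0$ and $t\to\infty$ in any manner.
Then $L$ and $\nu$ can be chosen so that $\Lambda_+/\Lambda_-\to1$.
\end{theorem}

Part (c) includes a probe placed at a fixed multiple of the Benjamin-Feir
length, since $B^2t=\epsilon^2k_0X/2$.

\begin{theorem}[highest wave]\label{th:max}
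Assume (\ref{S1}) and (\ref{S2}), and let $B>0$ and $t>b_1^2/(4\pi)$. For
every $\delta\in(0,1)$,
\[
\lim_{T\to\infty}\Prob\left(\frac{1-\delta}{\Lambda_+}
\le\frac{\xi_{\max}(T)}{\log T}\le\frac{1+\delta}{\Lambda_-}\right)=1 .
\]
The upper bound needs only (\ref{S1}) and $t>0$.
\end{theorem}

\subsection{Gaussian estimates}

Write $G=\mathcal K*W$, where $W$ is complex white noise and
$\widehat{\mathcal K}=\sqrt P$. We use Fernique's theorem and three
standard inequalities, valid for closed convex symmetric sets
$\mathcal E,\mathcal E'$:
\begin{itemize}
\item Cameron-Martin \cite{BOG}: for $w\in L^2$,
$\Prob(G\in\mathcal K*w+\mathcal E)\ge e^{-\|w\|^2}\Prob(G\in\mathcal E)$.
The same holds with $W$ and $w$ restricted to an interval.
\item Anderson \cite{BOG}: if $G=G^{\rm in}+G^{\rm out}$ with independent
centered Gaussian terms, then each term lies in $\mathcal E$ with
probability at least $\Prob(G\in\mathcal E)$.
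\item Gaussian correlation \cite{ROY}:
$\Prob(G\in\mathcal E\cap\mathcal E')\ge
\Prob(G\in\mathcal E)\Prob(G\in\mathcal E')$.
\end{itemize}
Constants may now depend on $s$, $B$, $\chi$ and $L$, but not on $T$.

On an interval $I$, the covariance operator of $G$ has eigenvalues
$e_n\le P(0)$ with sum $B^2|I|/2$. For $0<\vartheta<1/P(0)$ we have
$\Ex\exp(\vartheta\int_I|G|^2)=\prod_n(1-\vartheta e_n)^{-1}$, and so
\begin{equation}
\Prob\Big(\int_I|G|^2>y\Big)\le e^{-\vartheta y+C_\vartheta|I|}.
\label{mass}
\end{equation}

Fix $C_0>0$. By (\ref{mass}) and Fernique's theorem, the admissibility
conditions for $C_0G$ fail at some $x\in[n,n+1]$ with probability at most
$Ce^{-ch(n)}$. Since $h(n)\ge h+\log^2(1+|n|)$, summing over $n$ gives
\begin{equation}
\Prob(C_0G\text{ is not $h$-admissible})\le Ce^{-ch}. \label{adm}
\end{equation}
By the Leibniz rule there is $C_\chi\ge2$ with the following property. If
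$C_\chi v$ is $h$-admissible, then so is $2\tilde\chi v$, for every
translate $\tilde\chi$ of every $\chi_T$.

\subsection{Upper bounds}

Take $h=C_1\xi$, with $C_1$ so large that the right side of (\ref{adm})
is $o(e^{-\Lambda_-\xi})$ for $C_0=C_\chi$. Apply Proposition
\ref{prop:up} around an arbitrary point $x_0$. Outside the exceptional
event, $|u(x,t)|>B\xi$ for some $|x-x_0|\le1$ forces
\[
\int_{|x-x_0|\le R}|G|^2>2B\xi-C\rho .
\]
Both $R$ and $\rho$ are $o(\xi)$, and $2B/P(0)=\Lambda_-$. Letting
$\vartheta$ approach $1/P(0)$ in (\ref{mass}), we obtain
\[
\Prob\Big(\max_{|x-x_0|\le1}|u(x,t)|>B\xi\Big)\le e^{-(\Lambda_--o(1))\xi},
\]
uniformly in $x_0$ and $T$. This proves Theorem \ref{th:tail}(a). Taking
$\xi=(1+\delta)\log T/\Lambda_-$ and summing over $O(T)$ points $x_0$
proves the upper bound of Theorem \ref{th:max}.

\subsection{Lower bound for the survival function}

In this subsection and the next we replace $u$ by $Lu(Lx,L^2\tau)$, which
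again solves (\ref{nls}). We rescale $G$, $\mathcal K$ and the cutoff
accordingly. The probe is now at an odd multiple of $\pi/4$. The spectrum
is $LP(k/L)$, with decay exponent $\tilde b=b/L$. The amplitude in
Proposition \ref{prop:low} corresponds to the height
\[
\xi_N=(1-3\nu^2)N^2/(LB).
\]

Choose $C_*$ so that $C_\chi q$ is $C_*N^2$-admissible for all $N\ge1$.
Let $\mathcal E$ be the set of $v$ such that $3|v|\le e^{-9N}$ on
$|x|\le10/\nu$, and such that $3C_\chi v$ is both $C_*N^2$-admissible and
$N^{1/11}$-admissible. This set is convex and symmetric.

Let $v\in3\mathcal E$, and let $\tilde\chi=1$ on $|x|\le10/\nu$. Then
$\tilde\chi(q+v)$ is $C_*N^2$-admissible by convexity. It satisfies the
other hypotheses of Proposition \ref{prop:low} for large $N$, because
$|\partial^j(\tilde\chi v)|\le N^{1/22}+\log(1+|x|)$. Consequently, for
$|x_0|\le T/L-10/\nu$,
\begin{equation}
G(x_0+\cdot)\in q+3\mathcal E\quad\Longrightarrow\quad
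\text{the height at the probe exceeds $\xi_N$ at $x_0$}. \label{impl}
\end{equation}

We estimate $\Prob(G\in\mathcal E)$ by a Taylor expansion. The order of
magnitude of such small ball probabilities is known from \cite{AILZ}.
Since $\Ex|G^{(n)}|^2\le C(2n)!\,\tilde b^{-2n}$, the variables
$X_n=(\tilde b/8)^nG^{(n)}(0)/n!$ have variance at most $C16^{-n}$. If
$|X_n|\le r2^{-n-1}$ for all $n\ge0$, then $|G|\le r$ on an interval of
length $\tilde b/4$. By Gaussian correlation, this has probability at
least
\[
\prod_{n\ge0}\big(1-e^{-cr^24^n}\big)
=\exp\Big[-\frac{1+o(1)}{\log2}\log^2\frac1r\Big]\qquad(r\to0).
\]
For $r=e^{-9N}/3$ and large $N$, this exceeds $e^{-117N^2}$. At most
$1+80L/(\nu b)$ such intervals cover $|x|\le10/\nu$. Gaussian correlation
and (\ref{adm}) now give
\[
\Prob(G\in\mathcal E)\ge\exp\big[-10^4(1+L/(\nu b))N^2\big].
\]

Next, $\hat q(k)=(N+\frac12)\pi\sech(\pi k/2)$. Thus $q=\mathcal K*w$,
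where
\[
\|w\|^2=\frac{(N+\frac12)^2}{2B^2}\int\frac{\sech^2(\pi kL/2)}{s(k)}\,dk .
\]
Comparing with (\ref{Lp}), we find
\begin{equation}
p_N:=e^{-\|w\|^2}\Prob(G\in\mathcal E)\ge e^{-(\Lambda_++o(1))\xi_N}.
\label{pN}
\end{equation}
The Cameron-Martin inequality and (\ref{impl}) give $S_T(\xi_N)\ge p_N$.
Since $\xi_{N+1}/\xi_N\to1$, Theorem \ref{th:tail}(b) follows.

For part (c), take $\nu=\sqrt B$ and $L_*=\min(B^{-1/2},\sqrt t)$. The
numbers $\sqrt{4t/(\pi l)}$, with $l$ odd, decrease to zero from above
$\sqrt t$, and consecutive ones have ratio at most $\sqrt3$. So we may
choose $L\in[L_*,\sqrt3L_*]$. Then $L\to\infty$, and by dominated
convergence
\[
\frac L2\int\frac{\sech^2(\pi kL/2)}{s(k)}\,dk\to\frac2{\pi s(0)} .
\]
Also $B^2L(1+L/(\nu b))\to0$. Hence $\Lambda_+/\Lambda_-\to1$.

\subsection{Lower bound for the highest wave}

The events in (\ref{impl}) are very rare, and each depends on the whole
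record. We must show that one of them occurs in a typical record.

Let $N$ be the largest integer with
$\xi_N\le(1-\delta/2)\log T/\Lambda_+$, and put $\ell=e^{10N}=T^{o(1)}$.
The rescaled record contains $n=T^{1-o(1)}$ disjoint intervals of length
$2\ell$, with centers $x_i$. Write
\[
G(x_i+\cdot)=G_i^{\rm in}+G_i^{\rm out},
\]
where $G_i^{\rm in}$ is generated by the white noise in the $i$th
interval, and $G_i^{\rm out}$ by the rest.

Put $q^{\rm in}=\mathcal K*(w\mathbf 1_{|x|\le\ell})$. The events
$\mathcal A_i=\{G_i^{\rm in}\in q^{\rm in}+\mathcal E\}$ are independent.
By the Cameron-Martin and Anderson inequalities, their common probability
is at least $p_N$. By (\ref{pN}), $np_N\to\infty$. The number $Y$ of these
events that occur therefore satisfies $Y/\Ex Y\to1$ in probability.

It remains to control the two parts that were removed. Since $\log s$ is
Lipschitz, $x\mathcal K$ and $x\mathcal K'$ belong to $L^2$, and
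$\|xw\|\le CN$. It follows that $q-q^{\rm in}$ and its first $100$
derivatives are uniformly $O(N/\ell)$. Hence $q^{\rm in}-q\in\mathcal E$
for large $N$. It also follows that
\[
\Ex\max_{|x|\le10/\nu}|G_i^{\rm out}|^2\le C\ell^{-2}.
\]
By Markov's inequality, Anderson's inequality and (\ref{adm}), we get
$\Prob(G_i^{\rm out}\notin\mathcal E)\to0$.

Let $Y'$ count the indices $i$ for which $\mathcal A_i$ occurs but
$G_i^{\rm out}\notin\mathcal E$. Since $G_i^{\rm out}$ is independent of
$\mathcal A_i$, we have $\Ex Y'=o(\Ex Y)$. So $Y>Y'$ with probability
tending to one. In that case $G(x_i+\cdot)\in q+3\mathcal E$ for some $i$,
and (\ref{impl}) gives $\xi_{\max}>\xi_N\ge(1-\delta)\log T/\Lambda_+$.
This completes the proof of Theorem \ref{th:max}.

\section{Discussion and conclusions}\label{sec:con}

The experiments of \cite{ONO} showed that the Rayleigh law underestimates
large waves when the BFI is large. For the seas considered here, Theorem
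\ref{th:tail} shows that it does so for every positive BFI, at
sufficiently large heights. The same is true of any polynomial correction
of that law. The tail has Weibull exponent one instead of two.

Theorem \ref{th:max} shows that the change appears in a single long
record. Letting first $T\to\infty$, and then $B\to0$ and $t\to\infty$, we
obtain
\[
\frac{H_{\max}}{H_s}\sim\frac{\pi s(0)}2\,B\log T .
\]
The constant has a simple origin. An amplitude $|u|$ requires a nearby
initial mass $2|u|$, and a mass $M$ has probability about $e^{-M/P(0)}$.
A group of many solitons that come into phase at the probe attains this
limit.

The following comparison is only heuristic. The exponents $2\xi^2$ and
$\Lambda_-\xi$ cross at $\xi=1/(\pi s(0)B)$. A $\sech^2$ spectrum of unit
half-width has $s(0)\approx0.44$. The crossing is then at about $3.6$ for
$B=0.2$, which is beyond the range sampled in \cite{ONO}. It is at about
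$0.8$ and $0.6$ for $B=0.9$ and $1.2$. This is in qualitative agreement
with the observations.

The results have several limitations. They are asymptotic, and give no
numerical probability at $H=2H_s$. At finite BFI we determine the order
of the tail and of the highest wave, but not the exact constant. The
algebraic tail of the JONSWAP spectrum has to be cut off, and the lower
bounds need a background with exponential wings. Finally, the theorems
concern envelope heights in the one-dimensional NLS equation. At a fixed
physical steepness, the Dysthe corrections and wave breaking will
eventually modify the tail. Directional spreading is also left open.

\end{document}
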